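\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\vp}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\mean}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{Rmk}{Remark}
\newtheorem*{Def}{Definition}

\begin{document}

\title[Subspaces which are not isomorphic to their squares]
{Every Banach space contains \text{\boldmath$\ell_2$} or a subspace which is
not isomorphic to its square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{46B03, 46B20, 47L10}

\maketitle

\noindent
{\bf Abstract} We prove that every infinite dimensional Banach space, real or
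complex, contains either a copy of $\ell_2$ or an infinite dimensional subspace
$Y$ whose powers $Y,Y^2,Y^3,\ldots$ are pairwise non-isomorphic. Hence $\ell_2$
is the only minimal space all of whose subspaces are isomorphic to their
squares. If the space has a subsymmetric basis and does not contain $\ell_2$,
then $Y$ can be chosen so that its algebra of operators has a character.

\bigskip

\section{Introduction}\label{sec1}

In order to apply Pe{\l}czy\'nski's decomposition method one has to know that
certain spaces are isomorphic to their squares. G.~Androulakis and
Th.~Schlumprecht \cite{AS} found a large supply of such spaces inside
Schlumprecht's space $S$: any block sequence of $S$ can be thinned out until its
span has this property. This was the main step in their proof that $S$ is
subsequentially prime. Here we ask whether it can happen, in $S$ or in any
other space, that \emph{all} subspaces are isomorphic to their squares. (Unless
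we say otherwise, spaces and subspaces are closed and infinite dimensional.) We
show that this is impossible in every Banach space which does not contain
$\ell_2$. Such a space always has a subspace whose finite powers are pairwise
non-isomorphic (Theorem \ref{T:main}).

The question whether every Banach space is isomorphic to its square goes back to
Banach. The first counterexamples are due to C.~Bessaga and A.~Pe{\l}czy\'nski
\cite{BP} and to Z.~Semadeni \cite{Se}, and the first reflexive one to T.~Figiel
\cite{F}. S.~Szarek \cite{Sz} constructed a superreflexive space without complex
structure, and P.~Mankiewicz \cite{M} one whose algebra of operators has a
character. No hereditarily indecomposable space \cite{GM1} is a square, and
W.T.~Gowers and B.~Maurey \cite{GM2} found a space which is isomorphic to its
cube but not to its square. All these results concern spaces with a special
geometry. In the opposite direction, V.~Ferenczi and C.~Rosendal \cite{FR}
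showed that a space with an unconditional basis which has only few
non-isomorphic subspaces is isomorphic to its square.

The earlier result which is closest to ours is the theorem of R.~Komorowski and
N.~Tomczak-Jaegermann \cite{KT} that every Banach space contains $\ell_2$ or a
subspace without an unconditional basis (see \cite{A} for a refinement).
Together with Gowers' dichotomy \cite{G} it solved the homogeneous space
problem. We borrow from \cite{KT} the idea of placing two dimensional blocks
diagonally in a sum of several unconditional sequences, each of which prevails
over the others on suitable sets. By itself this does not distinguish a space
from its square, because an isomorphism may carry a block to a later one. We
prevent this by tying the blocks together along the edges of expander graphs.
These graphs come from the action of $SL_3(\mathbb Z)$ on finite projective
planes, which N.~Ozawa \cite{O} used for another problem about algebras of
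operators.

The powers of a space will be told apart by the following invariants.

\begin{Def}
Let $\cL(Y)$ be the algebra of bounded operators on $Y$, and let $\tau$ be a
linear functional on $\cL(Y)$ with $\tau(\mathrm{Id})=1$. We call $\tau$ a
{\em trace} if $\tau(AB)=\tau(BA)$, and a {\em character} if
$\tau(AB)=\tau(A)\tau(B)$, for all $A,B\in\cL(Y)$.
\end{Def}

If $\cL(Y)$ has a trace, then the powers of $Y$ are pairwise non-isomorphic.
Indeed, if $(A_{ji})$ is an isomorphism from $Y^m$ onto $Y^n$ with inverse
$(B_{ij})$, then $m=\sum_{i,j}\tau(B_{ij}A_{ji})=\sum_{i,j}\tau(A_{ji}B_{ij})=n$.

In Section \ref{sec2} we deduce the main result from two theorems, which are
proved in Sections \ref{sec3} and \ref{sec4}. Our method does not apply to
spaces in which every subspace contains $\ell_2$. We do not know whether a space
all of whose subspaces are isomorphic to their squares must be isomorphic to a
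Hilbert space.

We now fix the notation. The scalar field is $\K=\mathbb R$ or $\mathbb C$, and
$\#F$ is the cardinality of a set $F$. For $q=\infty$ the symbol $\ell_q$ stands
for $c_0$. Finite direct sums carry the $\ell_1$-sum of the norms.

By a {\em lattice} we mean a space with a given 1-unconditional basis $(e_c)$,
not necessarily normalized. Its vectors and functionals are viewed as functions
of $c$. A {\em lattice embedding} is an isomorphic embedding which maps the basis
to disjointly supported vectors. A {\em Euclidean sum} is a space
$(\sum_{d=1}^\infty\oplus\ell_2^d)_W$, where $W$ is a lattice with a normalized
basis. By Dvoretzky's theorem every $\ell_q$ contains a Euclidean sum.

An operator $F:E_1\to E_2$ between lattices has the matrix
$F(\om,c)=e_\om^*(Fe_c)$. For finitely supported $a\in E_1$ and $b\in E_2^*$ put
$$S_Fa(\om)=\Big(\sum_c|F(\om,c)a(c)|^2\Big)^{1/2},\qquad
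S_F^*b(c)=\Big(\sum_\om|b(\om)F(\om,c)|^2\Big)^{1/2}.$$
Averaging over the signs of $a$ and $b$ and using Khintchine's inequality in each
coordinate, we get
\begin{equation}\label{E:sq}
\|S_Fa\|_{E_2}\le2\|F\|\,\|a\|_{E_1}\quad\text{and}\quad
\|S_F^*b\|_{E_1^*}\le2\|F\|\,\|b\|_{E_2^*}.
\end{equation}

Let $\sigma_1,\ldots,\sigma_r$ be a symmetric generating set of
$\Gamma=SL_3(\mathbb Z)$. Let $P_i$ be the projective plane over the field whose
order is the $i$-th prime, and let $Q_n$ be the disjoint union of
$P_1,\ldots,P_n$. The group $\Gamma$ acts on all these sets.

\begin{Def}
Let $1\le q\le\infty$. A 1-unconditional family
$(x_{n,c}:n\in\N,\ c\in Q_n)$ is a {\em $q$-array} if for some $K\ge1$ the
following conditions hold.
\begin{enumerate}
\item[(A1)] $\|a\|_{\ell_q}\le\|\sum_{c\in Q_n}a(c)x_{n,c}\|\le K\|a\|_{\ell_q}$
for all $n$ and $a$.
\item[(A2)] For each $s\le r$ the map $x_{n,c}\mapsto x_{n,\sigma_sc}$ defines an
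operator of norm at most $K$ on the span of the family.
\item[(A3)] Either {\rm (I)} every selection is dominated by the unit vector
basis of $\ell_q$, or {\rm (II)} no selection is dominated by it.
\end{enumerate}
Here a {\em selection} is a sequence $(x_{n_t,c_t})_{t=1}^\infty$ with
$n_1<n_2<\ldots$. The array is {\em proper} if its closed span contains no copy
of $\ell_q$.
\end{Def}

\section{Every space without $\ell_2$ has a subspace with non-isomorphic powers}
\label{sec2}

Our main result reads as follows.

\begin{Thm}\label{T:main}
Every Banach space $X$ which contains no copy of $\ell_2$ has a subspace $Y$ such
that the spaces $Y^n$, $n\in\N$, are pairwise non-isomorphic.
\end{Thm}

It rests on the next two theorems, whose proofs we defer.

\begin{Thm}\label{T:array}
Let $Y$ be a lattice which contains no copy of $\ell_2$. Then $\cL(Y)$ has a
trace, or some power $Y^n$ contains a copy of the span of a proper array. If there
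is a lattice embedding of $Y^2$ into $Y$, then the second alternative holds with
$n=1$.
\end{Thm}

\begin{Thm}\label{T:char}
The closed span of a proper array has a subspace $Y$, with an unconditional finite
dimensional decomposition, such that $\cL(Y)$ has a character.
\end{Thm}

The following lemma will bring us back from $Y^n$ to the given space. We use
twice the standard fact that every subspace of a finite direct sum has a further
subspace on which one of the coordinate projections is an isomorphism.

\begin{Lem}\label{L:powers}
If $Z^{n^k}$ embeds into $Y^k$, then $Z$ has a subspace $Z'$ such that $(Z')^n$
embeds into $Y$.
\end{Lem}

\begin{proof}
We use induction on $k$, the case $k=1$ being trivial. Let $N=n^{k-1}$, and let
$T=(T_1,T_2):(Z^n)^N\to Y\oplus Y^{k-1}$ satisfy $\|Tz\|\ge\|z\|$. Suppose that
there is no $Z'$ as required. Then for each subspace $Z'\subset Z$ and each
operator from $(Z')^n$ to $Y$, no restriction to a subspace of finite codimension
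is an isomorphism. So the operator has norm at most $1/2$ on some subspace.

Put $Z_0=Z$. For $i=1,\ldots,N$ we can therefore choose a subspace $G_i$ of
$Z_{i-1}^n$, placed in the $i$-th summand of $(Z^n)^N$, such that
$\|T_1|_{G_i}\|\le1/2$ and a coordinate projection maps $G_i$ isomorphically onto
a subspace $Z_i$ of $Z_{i-1}$. Then $T_2$ is an isomorphism on
$G_1\oplus\ldots\oplus G_N$, which contains a copy of $Z_N^N$. Now the induction
hypothesis gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Suppose that every subspace $Y$ of $X$ has two isomorphic powers. Then for some
$k$ the space $Y^{k+1}$, and hence every power of $Y$, embeds into $Y^k$. By Lemma
\ref{L:powers}, for every subspace $Y$ and every $n$ there is $Z\subset Y$ such
that $Z^n$ embeds into $Y$. In particular $X$ has no hereditarily indecomposable
subspace.

Choose $X\supset Z_1\supset Z_2\supset\ldots$ such that $Z_n^{n+1}$ embeds into
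$X$, and let $Z$ be spanned by a basic sequence $(z_n)$ with $z_n\in Z_n$. Then
$Z$ embeds into $Z_n\oplus\K^{n-1}$, so $Z^n$ embeds into $Z_n^{n+1}$ and thus
into $X$. Gowers' dichotomy \cite{G} states that every Banach space has a subspace
which is hereditarily indecomposable or has an unconditional basis. So $Z$
contains a copy of a lattice $Y$, and all powers of $Y$ embed into $X$. By
Theorems \ref{T:array} and \ref{T:char} some subspace of $X$ has a trace on its
algebra of operators. Its powers are pairwise non-isomorphic, a contradiction.
\end{proof}

A space is {\em minimal} if it embeds into all of its subspaces. A minimal space
which contains $\ell_2$ is isomorphic to $\ell_2$, and so we obtain:

\begin{Cor}\label{C:min}
If all subspaces of $X$ are isomorphic to their squares, then every subspace of
$X$ contains $\ell_2$. If in addition $X$ is minimal, then $X$ is isomorphic to
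$\ell_2$.
\end{Cor}

\begin{Cor}\label{C:char}
Let $X$ have an unconditional basis $(e_n)$ which is equivalent to $(e_{2n})$ and
to $(e_{2n-1})$, and assume that $X$ does not contain $\ell_2$. Then $X$ has a
subspace $Y$ such that $\cL(Y)$ has a character. This subspace is not isomorphic
to $Z^k$ for any space $Z$ and any $k\ge2$, and in the real case it has no complex
structure.
\end{Cor}

\begin{proof}
The first assertion follows from Theorems \ref{T:array} and \ref{T:char}. For the
second, note that the algebra of $k\times k$ matrices has no character, and that a
real character excludes an operator with square $-\mathrm{Id}$.
\end{proof}

Corollary \ref{C:char} applies to $S$, and also to Tsirelson's space, its dual and
its convexifications (see \cite{CS}).

\section{An unconditional basis yields a trace or an array}\label{sec3}

In this section we prove Theorem \ref{T:array}. It splits into two propositions.

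\begin{Prop}\label{P:square}
If $W$ is a lattice and there is a lattice embedding of $W^2$ into $W$, then $W$
contains a $q$-array for some $q$.
\end{Prop}

\begin{Prop}\label{P:trace}
Let $Y$ be a lattice which contains no copy of a Euclidean sum. Assume that for no
$n$ there is a lattice embedding of $Y^{2n}$ into $Y^n$. Then $\cL(Y)$ has a trace.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{T:array}]
Every Euclidean sum $(\sum\oplus\ell_2^d)_W$ contains a 2-array. Indeed, pass to a
subsequence of the basis of $W$ which either is dominated by the basis of $\ell_2$
or has no further subsequence with this property. We may assume that the $n$-th
remaining summand has dimension at least $\#Q_n$, and we let $(x_{n,c})_{c\in Q_n}$
be orthonormal in it. If $Y$ contains a copy of this sum, the array is proper and
we are done.

Otherwise $Y$ contains no $\ell_q$, and hence no $Y^n$ does. So all arrays in $Y^n$
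are proper, and we apply Proposition \ref{P:square} to $W=Y^n$ or Proposition
\ref{P:trace} to $Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:square}]
By Krivine's theorem \cite{K} some $\ell_q$ is block finitely represented in the
basis of $W$. So there are disjointly supported vectors $y_{n,i}$, $i\le n$, such
that each row satisfies
$\|a\|_{\ell_q}\le\|\sum_ia(i)y_{n,i}\|\le2\|a\|_{\ell_q}$.

We first achieve (A3). Take an ultrafilter on the set of these vectors, each member
of which contains arbitrarily large subsets of single rows. The words ``almost
all'' refer to this ultrafilter. Let $k\in\N$. A finite set $F$ of our vectors has
{\em $k$-rank} $0$ if $\|\sum_{y\in F}a(y)y\|>k\|a\|_{\ell_q}$ for some $a$. For an
ordinal $\alpha>0$, it has $k$-rank at most $\alpha$ if $F\cup\{y\}$ has $k$-rank
less than $\alpha$ for almost all $y$. Given $F$ and $k$, almost all $y$ satisfy
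the following: if $F$ has no $k$-rank, then neither has $F\cup\{y\}$, and if $F$
has positive $k$-rank, then $F\cup\{y\}$ has a smaller one. Choose subsets
$H_1,H_2,\ldots$ of distinct rows, with $\#H_n=\#Q_n$, such that this holds for all
$y\in H_n$, $k\le n$ and $F\subset H_1\cup\ldots\cup H_{n-1}$. Write
$H_n=\{z_{n,c}:c\in Q_n\}$.

If for some $k$ the empty set has no $k$-rank, then all selections from
$(z_{n,c})$ with $n_1\ge k$ are $k$-dominated by the basis of $\ell_q$. Otherwise
every selection contains, for every $k$, a set of $k$-rank $0$, and so no selection
is dominated.

Next we achieve (A2). By iterating the hypothesis we find lattice embeddings
$V_0,\ldots,V_r$ of $W$ into itself, with disjointly supported ranges, such that
$\|x\|\le\|V_jx\|\le M\|x\|$. For a finitely supported function $f$ on
$\{(n,c):c\in Q_n\}$ and $\gamma\in\Gamma$ put $z(f)=\sum f(n,c)z_{n,c}$ and
$f^\gamma(n,c)=f(n,\gamma c)$. With $\theta=1/(2rM)$ define
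$$x(f)=\sum_{k=0}^\infty\theta^k\sum_{j_1,\ldots,j_k=1}^r
V_{j_1}\cdots V_{j_k}V_0\,z(f^{\sigma_{j_1}\cdots\sigma_{j_k}}).$$
The operators $V_{j_1}\cdots V_{j_k}V_0$ preserve disjointness and have disjointly
supported ranges. Hence the images $x_{n,c}$ of the unit vectors under
$f\mapsto x(f)$ are disjointly supported, and
$$\|z(f)\|\le\|x(f)\|\le2M\max_{\gamma\in\Gamma}\|z(f^\gamma)\|.$$
This gives (A1) and (A3) for $(x_{n,c})$. Finally,
$x(f)=V_0z(f)+\theta\sum_{s=1}^rV_s\,x(f^{\sigma_s})$ with disjoint summands. Thus
$\|x(f^{\sigma_s})\|\le\theta^{-1}\|x(f)\|$, which gives (A2).
\end{proof}

For the proof of Proposition \ref{P:trace} let the basis of $Y$ be indexed by $\N$.
Fix $A,B\in\cL(Y)$ of norm at most 1, and put
$$\nu(c,\om)=|B(c,\om)A(\om,c)|.$$
By unconditionality all row sums and column sums of $\nu$ are at most 1. The next
two lemmas follow the plan of the work of P.G.~Casazza and N.J.~Kalton \cite{CK}
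on lattice anti-Euclidean spaces. The difference is that our $Y$ may contain many
copies of $\ell_2^n$, and only Euclidean sums are excluded.

\begin{Lem}\label{L:disj}
Let $D\subset\N$, $\delta>0$ and $k\in\N$. For $c\in D$ let $\Omega_c\subset\N$
satisfy $\sum_{\om\in\Omega_c}\nu(c,\om)\ge\delta$. For $\om\in\Omega_c$ let
$i(c,\om)\le k$, where $i(\cdot,\om)$ is injective for each $\om$. Let $x_c\in Y^k$
have the entry $|A(\om,c)|$ at the place $\om$ of the summand $i(c,\om)$, for
$\om\in\Omega_c$, and the entry $0$ elsewhere. Then $(x_c)_{c\in D}$ is disjointly
supported and equivalent to $(e_c)_{c\in D}$.
\end{Lem}

\begin{proof}
Disjointness is clear. Let $a,b\ge0$ be finitely supported in $D$, and write
$z=\sum a(c)x_c=(z_1,\ldots,z_k)$. Then $z_i\le S_Aa$, so $\|z\|\le2k\|a\|$ by
(\ref{E:sq}). Moreover
$\delta\sum_ca(c)b(c)\le\sum_{i,\om}z_i(\om)S_B^*b(\om)\le2\|z\|\,\|b\|_{Y^*}$.
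\end{proof}

\begin{Lem}\label{L:overlap}
Assume that $Y$ contains no copy of a Euclidean sum, and let $\vp>0$. Then there
are $\gamma>0$ and $n_0$ with the following property. If $G\subset\N\times\N$, and
$\lambda$ is a finitely supported probability on $\{c:c\ge n_0\}$ with
$\sum_{(c,\om)\in G}\lambda(c)\nu(c,\om)\ge\vp$, then
$$\sum_\om\max_c\ \lambda(c)\nu(c,\om)1_G(c,\om)\ge\gamma.$$
\end{Lem}

\begin{proof}
Suppose that this fails for $\vp$. Fix $d\in\N$ and choose $L\in\N$ with
$2^{-L}\le2^{-d}\vp/(4d^2)$. Let $\gamma$ be small, depending on $d,L,\vp$. Take
$G$ and $\lambda$ which violate the conclusion, with $\supp\lambda$ as far to the
right as we please. From them we construct the $d$-th summand of a Euclidean sum.

\smallskip\noindent{\em Step 1.}
By Lozanovskii's factorization theorem \cite{Lo} we can write
$\lambda=\alpha\beta$, where $\alpha,\beta\ge0$ have the same support as $\lambda$,
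$\|\alpha\|_Y\le1$ and $\|\beta\|_{Y^*}\le1$. Put
$$u(c,\om)=\alpha(c)|A(\om,c)|,\quad v(c,\om)=\beta(c)|B(c,\om)|,\quad
g=S_A\alpha,\quad g^*=S_B^*\beta.$$
Then $uv=\lambda\nu$, and $\sum_\om g(\om)g^*(\om)\le4$ by (\ref{E:sq}). We may
assume that $uv>0$ on $G$. Let $w=g/g^*$ and $R=32/\vp$. Remove from $G$ the pairs
with $u>Rwv$ or $wv>Ru$. On these pairs $uv<u^2/(Rw)$, respectively $uv<wv^2/R$, so
the sum of $uv$ over them is at most $2\sum gg^*/R\le\vp/4$. Then remove all rows
$c$ in which the remaining sum of $uv$ is less than $\vp\lambda(c)/4$.

Let $F\subset\supp\lambda$ be the set of rows which are left. Put $\mu=uv$ on the
pairs which are left, and $\mu=0$ elsewhere. As a measure on $F\times\N$, $\mu$ has
total mass between $\vp/2$ and 1, and
\begin{equation}\label{E:mu}
\frac\vp4\lambda(c)\le\mu(c,\N)\le\lambda(c)\ \text{ for }c\in F,\qquad
\frac{w\mu}R\le u^2\le Rw\mu\ \text{ on }\supp\mu.
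\end{equation}

\smallskip\noindent{\em Step 2.}
Put each $c\in F$, independently and at random, into one of the sets
$F_1,\ldots,F_d$. Then $\mu(F_t,\om)$ has mean $\mu(F,\om)/d$ and variance at most
$\mu(F,\om)\max_c\mu(c,\om)$. Since $\sum_\om\max_c\mu(c,\om)<\gamma$, the
Cauchy--Schwarz inequality yields a partition with
$$\sum_{t=1}^d\sum_\om|\mu(F_t,\om)-\mu(F,\om)/d|\le d\sqrt\gamma.$$
Let $M_0$ be the set of $\om$ for which one of these $d$ differences exceeds
$\mu(F,\om)/(2d)$. Then $\mu(F,M_0)\le2d^2\sqrt\gamma$. Define increasing sequences
of sets by
\begin{align*}
N_s&=\{c\in F:\mu(c,M_s)>\mu(c,\N)/2\},\\
M_{s+1}&=M_s\cup\{\om:\mu(N_s,\om)>\mu(F,\om)/(4d)\}.
\end{align*}
We have $\mu(N_s,\N)\le2\mu(F,M_s)$, and hence $\mu(F,M_{s+1})\le9d\,\mu(F,M_s)$.
So if $\gamma$ is small enough,
\begin{equation}\label{E:mass}
\mu(F_t\setminus N_L,\N)\ge\vp/(4d)\quad\text{for all }t\le d.
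\end{equation}

Let $s(c)$ be the least $s\le L$ with $c\in N_s$, and $s(c)=L$ if there is none.
Define $s'(\om)$ in the same way from the sets $M_s$. Put $\xi(c)=2^{s(c)-L}$. Put
$\zeta(\om)=2^{s'(\om)-L}$ for $\om\notin M_0$, and $\zeta=0$ on $M_0$. We claim that
\begin{align}
\sum_{c\in F_t}\xi(c)^2\mu(c,\om)&\ge\frac{\zeta(\om)^2\mu(F,\om)}{16d}
&&\text{for all $t$ and $\om$},\label{E:col}\\
\sum_\om\zeta(\om)\mu(c,\om)&\ge\frac{\xi(c)\mu(c,\N)}2
&&\text{for }c\in F\setminus N_0.\label{E:row}
\end{align}
If $s'(\om)=s\ge1$, then $\om\notin M_{s-1}$. With $N_{-1}=\emptyset$ it follows
that $\mu(F_t\setminus N_{s-2},\om)\ge\mu(F,\om)/(4d)$, and $\xi\ge\zeta(\om)/2$
outside $N_{s-2}$. This proves (\ref{E:col}). If $s(c)=s\ge1$, then
$c\notin N_{s-1}$. So at least half of the mass of the row $c$ lies outside
$M_{s-1}$, where $\zeta\ge\xi(c)$. This proves (\ref{E:row}).

\smallskip\noindent{\em Step 3.}
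For $h\in\ell_2^d$ define
$$x_d(h)=\sum_{t=1}^dh_t\sum_{c\in F_t}\xi(c)\alpha(c)e_c.$$
We test with the restriction of $\beta$ to $F_t\setminus N_L$, where $\xi=1$. By
(\ref{E:mu}) and (\ref{E:mass}) we get $\|x_d(h)\|\ge\vp\|h\|_2/(4d^2)$. Therefore
\begin{equation}\label{E:N0}
\|1_{N_0}x_d(h')\|\le2^{-L}\|h'\|_2\le2^{-d}\|x_d(h)\|
\quad\text{whenever }\|h'\|_2=\|h\|_2.
\end{equation}
For such $h$ and $h'$ put $\psi_d(c,\om)=|h'_t|\zeta(\om)u(c,\om)$ if $c\in F_t$ and
$\mu(c,\om)>0$, and $\psi_d=0$ elsewhere. Outside $M_0$ we have
$\mu(F_t,\om)\le2\mu(F,\om)/d$. Hence (\ref{E:mu}) and (\ref{E:col}) give
\begin{align}\label{E:psi1}
\sum_c\psi_d(c,\om)^2&\le Rw(\om)\zeta(\om)^2\|h\|_2^2\,\frac{2\mu(F,\om)}d\\
&\le32Rw(\om)\sum_t|h_t|^2\sum_{c\in F_t}\xi(c)^2\mu(c,\om)
\le32R^2\big(S_Ax_d(h)(\om)\big)^2.\notag
\end{align}
For $c\in F_t\setminus N_0$ we obtain from (\ref{E:row}) and (\ref{E:mu}) that
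\begin{equation}\label{E:psi2}
\sum_\om|B(c,\om)|\psi_d(c,\om)=\frac{|h'_t|}{\beta(c)}\sum_\om\zeta(\om)\mu(c,\om)
\ge\frac\vp8|x_d(h')(c)|.
\end{equation}

\smallskip\noindent{\em Step 4.}
Carry out this construction for $d=1,2,\ldots$ with pairwise disjoint sets $F$. Let
$z=\sum x_d(h^{(d)})$ and $z'=\sum x_d(h'^{(d)})$ be finite sums with
$\|h^{(d)}\|_2=\|h'^{(d)}\|_2$ for all $d$, and let $\psi=\sum\psi_d$. Summing
(\ref{E:psi1}) over $d$ we get $\|\psi(\cdot,\om)\|_2\le6R\,S_Az(\om)$. So for
finitely supported $b\ge0$ with $\|b\|_{Y^*}\le1$,
$$\sum_{c,\om}b(c)|B(c,\om)|\psi(c,\om)\le6R\sum_\om S_B^*b(\om)\,S_Az(\om)
\le24R\|z\|.$$
By (\ref{E:psi2}) and (\ref{E:N0}) this implies $\|z'\|\le(192R/\vp+1)\|z\|$. Thus
the ranges of the maps $x_d$ span a copy of a Euclidean sum, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:trace}]
We first find an invariant mean, as in Tarski's alternative (see \cite{W}). For a
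bounded function $f:\N\to\{0,1,2,\ldots\}$ let $Y_f$ be the sublattice of a power of
$Y$ which is spanned by the first $f(c)$ copies of $e_c$, $c\in\N$. It may be finite
dimensional. Write $f\preceq g$ if there is a lattice embedding of $Y_f$ into $Y_g$.
This relation is transitive and contains the pointwise order. It is compatible with
addition, since $Y_{f+g}$ and $Y_f\oplus Y_g$ are isomorphic as lattices.

There are no $f\preceq g$ with $f\ge g+1$. Otherwise $g+1\preceq g$, and for
$n\ge\max(1,\sup g)$ we would get $2n\preceq g+2n\preceq g\preceq n$, against the
hypothesis. By rational approximation it follows that the convex cone generated by
$\{f-g:f\preceq g\}$ in the real space $\ell_\infty$ misses the open cone
$\{h:\inf h>0\}$. The Hahn--Banach theorem gives a positive functional $\mean$ on
$\ell_\infty$ with
$$\mean(1)=1,\qquad\mean(f)\le\mean(g)\ \text{ whenever }f\preceq g.$$
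Write $\mean(D)=\mean(1_D)$. If $D$ is finite, then $N1_D\preceq1$ for all $N$, so
$\mean(D)=0$. We show that $\tau(T)=\mean(c\mapsto T(c,c))$ is a trace.

Let $A,B$ and $\nu$ be as above. Then $\tau(BA)$ is the mean of the row sums, and
$\tau(AB)$ the mean of the column sums, of the matrix
$(B(c,\om)A(\om,c))_{c,\om}$. Let $\delta>0$. The set $\{\nu\ge\delta\}$ has at most
$1/\delta$ points in each row and column. So it is a finite disjoint union of graphs
of injections $\pi:D\to\N$. For $D'\subset D$, Lemma \ref{L:disj} with
$\Omega_c=\{\pi c\}$ gives $1_{D'}\preceq1_{\pi D'}$. Exchanging $A$ and $B$ gives
the converse, so $\mean(D')=\mean(\pi D')$. Hence the entries with $\nu\ge\delta$
contribute the same amount to $\tau(BA)$ and to $\tau(AB)$. By symmetry it remains
to show that
\begin{equation}\label{E:light}
\lim_{\delta\to0}\mean\Big(c\mapsto\sum_\om\nu_\delta(c,\om)\Big)=0,
\quad\text{where }\nu_\delta=\nu1_{\{\nu<\delta\}}.
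\end{equation}

Let $\vp>0$, take $\gamma$ and $n_0$ from Lemma \ref{L:overlap}, and put
$D_\delta=\{c\ge n_0:\sum_\om\nu_\delta(c,\om)\ge\vp\}$. Consider the compact convex
set of all $p:D_\delta\times\N\to[0,1]$ with $\sum_cp(c,\om)\le1$ for every $\om$. On
it the functions $\Phi_c(p)=\sum_\om p(c,\om)\nu_\delta(c,\om)$ are continuous and
affine. By Lemma \ref{L:overlap} each convex combination of them has maximum at
least $\gamma$. By the minimax theorem and compactness there is one $p$ with
$\Phi_c(p)\ge\gamma$ for all $c\in D_\delta$.

Let $\Omega_c=\{\om:p(c,\om)\ge\gamma/2,\ \nu(c,\om)<\delta\}$. Then
$\sum_{\om\in\Omega_c}\nu(c,\om)\ge\gamma/2$. Every $\om$ lies in at most
$k=\lceil2/\gamma\rceil$ of these sets, so we can choose $i(c,\om)\le k$ as in Lemma
\ref{L:disj}. Each $\Omega_c$ contains $N=\lfloor\gamma/(4\delta)\rfloor$ disjoint
sets on which $\nu(c,\cdot)$ has sum at least $\delta$. Lemma \ref{L:disj} now
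provides $N$ copies of $(e_c)_{c\in D_\delta}$ in $Y^k$, all of whose vectors are
disjointly supported. Thus $N1_{D_\delta}\preceq k$ and $N\mean(D_\delta)\le k$. As
$k$ does not depend on $\delta$, we get $\mean(D_\delta)\to0$. Since $\vp$ was
arbitrary, (\ref{E:light}) follows.
\end{proof}

\section{A proper array yields a subspace with a character}\label{sec4}

This section contains the proof of Theorem \ref{T:char}. Let $(x_{n,c})$ be a proper
$q$-array with constant $K$, and put $m=3r+8$.

A {\em $k$-system} consists of a nonempty set $I\subset\N$ and, for $l\le k$ and
$i\in I$, weights $w(l,i)>0$ and rows $n(l,i)\ge i$. We require that
$n(l,i)\ne n(l',i')$ whenever $l\ne l'$. The $P_i$, $i\in I$, are the {\em planes}
of the system, and $\Omega$ is their disjoint union. For $c\in P_i$ and finitely
supported $a:\Omega\to\K$ we put
$$e_{l,c}=w(l,i)x_{n(l,i),c},\qquad\|a\|_l=\Big\|\sum_ca(c)e_{l,c}\Big\|,\qquad
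\|a\|_{\ne j}=\sum_{l\le k,\ l\ne j}\|a\|_l.$$
By (A2),
\begin{equation}\label{E:inv}
\|a\circ\sigma_s\|_l\le K\|a\|_l\quad\text{for }s\le r\text{ and }l\le k.
\end{equation}
A set $M\subset\Omega$ is {\em $j$-small} if there is a constant $C$ with
$\|a\|_j\le C\|a\|_{\ne j}$ for all $a$ supported in $M$. Finite unions of $j$-small
sets are $j$-small.

\begin{Prop}\label{P:system}
There is an infinite $m$-system with the following property. If $M_j$ is $j$-small
for $j=1,\ldots,m$, then some plane of the system is disjoint from
$M_1\cup\ldots\cup M_m$.
\end{Prop}

\begin{proof}
Call $(M_1,\ldots,M_k)$ a {\em cover} of a $k$-system if $\bigcup M_j$ meets each of
its planes. Finite systems are {\em successive} if the indices of each are larger
than all indices and rows of the preceding ones. It is enough to find, for each
$\vp>0$, finite $m$-systems with arbitrarily large $\min I$ such that for every cover
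there are $j$ and $a\ne0$, supported in $M_j$, with $\|a\|_{\ne j}\le\vp\|a\|_j$.
Indeed, the union of successive systems of this kind for $\vp=1,1/2,1/3,\ldots$ is as
required.

In both cases of (A3) we construct finite $k$-systems, with arbitrarily large
$\min I$, by induction on $k$. For $k=0$ we take a single plane, which has no cover.

\smallskip\noindent{\em Case} (I). Fix $0<\vp<1$. Our $k$-systems will have the
weights $w(l,i)=\vp^l$, and for every cover there will be $j$ and $a\ne0$, supported
in $M_j$, with
\begin{equation}\label{E:caseI}
\|a\|_j\ge\vp^j\|a\|_{\ell_q}\quad\text{and}\quad
\|a\|_l\le K\vp^{j+1}\|a\|_{\ell_q}\ \text{ for }l\ne j.
\end{equation}
For $k=m$ this gives $\|a\|_{\ne j}\le mK\vp\|a\|_j$, which suffices.

Take successive $(k-1)$-systems of this kind, on sets $\Omega_1,\Omega_2,\ldots$. For
any $c_t\in\Omega_t$ the sequence $y_t=\sum_{l<k}e_{l,c_t}$ is dominated by the basis
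of $\ell_q$, by (I). As the array is proper, it does not dominate that basis. By
K\"onig's lemma there is $N$ such that for every choice of $c_1,\ldots,c_N$ some
$a\ne0$ satisfies $\|\sum_{t\le N}a(c_t)y_t\|\le\vp^{k+1}\|a\|_{\ell_q}$. Form the
union of the first $N$ systems, and put $e_{k,c}=\vp^kx_{n,c}$ with a single new row
$n$.

Consider a cover. If $M_k$ meets every $\Omega_t$, we pick $c_t\in M_k\cap\Omega_t$
and get (\ref{E:caseI}) with $j=k$. If $M_k$ misses $\Omega_t$, the induction
hypothesis for $\Omega_t$ gives $j<k$ and $a$. Then (\ref{E:caseI}) holds also for
$l=k$, by (A1).

\smallskip\noindent{\em Case} (II). For all $0<\vp<1$ we construct $k$-systems with
$\|e_{l,c}\|\le\vp$ for all $l,c$, such that for every cover there are $j$ and
$a\ne0$, supported in $M_j$, with
\begin{equation}\label{E:caseII}
\|a\|_{\ell_q}+\|a\|_{\ne j}\le\vp\|a\|_j.
\end{equation}
Take successive $(k-1)$-systems on $\Omega_1,\Omega_2,\ldots$, where the $t$-th one
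has the parameter $2^{-t}\vp$. Leave an unused row $n_t$ between the $t$-th system
and the next. Put $e_{k,c}=(\vp/K)x_{n_t,c}$ for $c\in\Omega_t$. By (II) and
K\"onig's lemma there is $N$ such that for every choice of $c_t\in\Omega_t$,
$t\le N$, some $a$ supported in $\{c_1,\ldots,c_N\}$ has $\|a\|_{\ell_q}=1$ and
$\|a\|_k\ge k/\vp$. Keep the first $N$ systems.

Consider a cover. If $M_k$ meets every $\Omega_t$, then such an $a$ can be chosen
with support in $M_k$. It satisfies (\ref{E:caseII}) with $j=k$, because
$\|a\|_l\le\sum_t2^{-t}\vp\le1$ for $l<k$. If $M_k$ misses $\Omega_t$, take $j<k$ and
$a$ from the induction hypothesis for $\Omega_t$. Since $\|a\|_k\le\|a\|_{\ell_q}$,
the left side of (\ref{E:caseII}) is at most $2\cdot2^{-t}\vp\|a\|_j$.
\end{proof}

Fix a system as in Proposition \ref{P:system}. We now define $Y$. Choose
$\chi:\Omega\to\{0,1\}$ which takes each value on at least a third of every plane.
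Let $U_1,\ldots,U_m$ be a list of operators on $c_{00}(\Omega)$ which contains the
zero operator five times, the multiplication by $\chi$ three times, and each of the
operators $a\mapsto a\circ\sigma_s$ three times. Let $t_1,\ldots,t_m$ be
algebraically independent real numbers. With a small $\eta>0$, to be fixed in Lemma
\ref{L:alg}, put
$$T_l=t_l\,\mathrm{Id}+\eta U_l,\qquad L_l(x,y)=y-T_lx,\qquad J_lx=(x,T_lx).$$
The space $Y$ is the completion of $c_{00}(\Omega)\oplus c_{00}(\Omega)$ under the
norm
$$\|v\|=\sum_{l=1}^m\|L_lv\|_l.$$
The map $v\mapsto\sum_{l,c}(L_lv)(c)e_{l,c}$ embeds $Y$ into the closed span of the
array. The spaces $\K^{P_i}\oplus\K^{P_i}$, $i\in I$, form a 1-unconditional
decomposition of $Y$.

An operator $A\in\cL(Y)$ is given by a $2\times2$ block matrix $(A_{uv})$, whose
blocks are scalar matrices indexed by $\Omega\times\Omega$. We write $A(\om,c)$ for
the $2\times2$ matrix $(A_{uv}(\om,c))$, and put
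$$\tau_i(A)=\frac1{2\#P_i}\sum_{c\in P_i}\tr A(c,c).$$
This is the normalized trace of a compression of $A$, so $|\tau_i(A)|\le\|A\|$. The
character will be a limit of the functionals $\tau_i$.

We need local norms for matrices. Let $d$ be the distance in the graph on $P_i$ with
the edges $\{c,\sigma_sc\}$, and let $\kappa=1/(2rK)$. For a scalar matrix $F$ put
$$[F]_{\om,c}=\max\kappa^{d(\om,\om')+d(c,c')}|F(\om',c')|,$$
where $\om'$ runs through the plane of $\om$, and $c'$ through the plane of $c$. For a
block matrix we add these numbers over the blocks. Multiplication by some $U_l$, from
either side, increases $[F]_{\om,c}$ at most by the factor $\kappa^{-1}$. For a scalar
matrix $f$, the block diagonal matrix with the blocks $f,f$ is denoted by $f\one$.
From now on $C$ denotes constants which depend only on $K$, the $\sigma_s$, the $t_l$
and $\eta$.

\begin{Lem}\label{L:alg}
If $\eta$ is small enough, then the following holds for each of the seminorms
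$[\,\cdot\,]=[\,\cdot\,]_{\om,c}$.
\begin{enumerate}
\item[(a)] Let $l\ne l'$. Then $[F]\le C([L_lF]+[L_{l'}F])$ if $F$ has two block rows,
and $[F]\le C([FJ_l]+[FJ_{l'}])$ if $F$ has two block columns.
\item[(b)] Let $F$ be a $2\times2$ block matrix, let $G\subset\{1,\ldots,m\}$ with
$\#G\ge m-2$, and let $l:G\to\{1,\ldots,m\}$ be injective. Put
$e=\sum_{j\in G}[L_{l(j)}FJ_j]$. If $l(j)\ne j$ for some $j$, then $[F]\le Ce$. If
$l(j)=j$ for all $j\in G$, then $f=F_{11}$ satisfies
$$[F-f\one]\le Ce\quad\text{and}\quad[U_jf-fU_j]\le Ce\ \text{ for all }j\le m.$$
\end{enumerate}
\end{Lem}

\begin{proof}
(a) If $F_1,F_2$ are the rows of $F$, then $L_lF-L_{l'}F=(T_{l'}-T_l)F_1$ has seminorm
at least $(|t_l-t_{l'}|-2\eta/\kappa)[F_1]$, and $F_2=L_lF+T_lF_1$. Columns are
treated in the same way.

(b) We have
\begin{equation}\label{E:LFJ}
L_lFJ_j=F_{21}+F_{22}T_j-T_lF_{11}-T_lF_{12}T_j.
\end{equation}
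Suppose that the scalar matrix with the rows $(1,t_j,t_{l(j)},t_jt_{l(j)})$, $j\in G$,
has rank less than 4. Then a nonzero polynomial $b_0+b_1x+b_2y+b_3xy$ vanishes at all
points $(t_j,t_{l(j)})$. These are at least six points, no two of which share a
coordinate. So they do not lie on the union of a horizontal and a vertical line, and
hence $b_0b_3\ne b_1b_2$. Thus a M\"obius transformation maps $t_j$ to $t_{l(j)}$ for
all $j\in G$. It preserves cross ratios, so by algebraic independence $l$ maps every
four element subset of $G$ onto itself. This forces $l(j)=j$ for all $j\in G$.

So if $l(j)\ne j$ for some $j$, the rank is 4. Replacing the $T$'s in (\ref{E:LFJ}) by
the $t$'s, we get $[F]\le C_0(e+\eta[F])$ with $C_0$ independent of $\eta\le1$. We
require $\eta\le1/(2C_0)$ for each of the finitely many choices of $G$ and $l$.

Now let $l(j)=j$ on $G$. At least three $j\in G$ have $U_j=0$, and for them
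$L_jFJ_j=F_{21}+t_j(F_{22}-F_{11})-t_j^2F_{12}$. Inverting a Vandermonde matrix gives
$[F-f\one]\le Ce$. Finally, $L_j(f\one)J_j=\eta(fU_j-U_jf)$, and every operator of our
list occurs with an index in $G$.
\end{proof}

Let $A,B\in\cL(Y)$ have norm at most 1. For $j\le m$ and $\om,c\in\Omega$ define
\begin{align*}
D_j(\om,c)&=\min_{l\le m}\Big([AJ_j]_{\om,c}\,[L_jBJ_l]_{c,\om}
+[L_lAJ_j]_{\om,c}\,[L_jB]_{c,\om}\Big),\\
\delta_j(c)&=[L_jAJ_j]_{c,c}+[L_jBJ_j]_{c,c}+\sum_\om D_j(\om,c).
\end{align*}
The next two lemmas show that the $\delta_j$ are small outside small sets, and that
$\tau_i$ is almost multiplicative where they are small.

\begin{Lem}\label{L:small}
For every $\theta>0$ the set $\{c:\delta_j(c)>\theta\}$ is $j$-small.
\end{Lem}

\begin{proof}
Put $\|\cdot\|_0=\sum_{l=1}^m\|\cdot\|_l$. Since $L_lJ_j=T_j-T_l$, it follows from
(\ref{E:inv}) that $J_j$ is bounded from $\|\cdot\|_{\ne j}$ to $Y$. Likewise the maps
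$x\mapsto(x,0)$ and $x\mapsto(0,x)$ are bounded from $\|\cdot\|_0$ to $Y$, and $L_l$ is
bounded from $Y$ to $\|\cdot\|_l$.

Let $F$ be an operator between two of these lattice norms. Then
$[F]_{\om,c}\le\sum_{v,w}\kappa^{|v|+|w|}|F(v\om,wc)|$, where $v$ and $w$ run through
the words in $\sigma_1,\ldots,\sigma_r$. The operator with the matrix $F(v\om,wc)$ has
norm at most $K^{|v|+|w|}\|F\|$, and $\sum_w(\kappa K)^{|w|}=2$. Hence (\ref{E:sq})
remains true, with the constant 8, when $|F(\om,c)|$ is replaced by $[F]_{\om,c}$.

Let $a,b\ge0$ be finitely supported, with $\|a\|_{\ne j}\le1$ and with $b$ in the unit
ball of the dual norm of $\|\cdot\|_j$. Put
\begin{gather*}
\rho_l(\om)=\Big(\sum_ca(c)^2[L_lAJ_j]_{\om,c}^2\Big)^{1/2},\\
\varphi_l(\om)=\Big(\sum_cb(c)^2[L_jBJ_l]_{c,\om}^2\Big)^{1/2},\qquad
\varphi_0(\om)=\Big(\sum_cb(c)^2[L_jB]_{c,\om}^2\Big)^{1/2}.
\end{gather*}
By the preceding paragraphs $\|\rho_l\|_l\le C$. Also, $\varphi_l$ has norm at most $C$
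in the dual of $\|\cdot\|_{\ne l}$, and $\varphi_0$ has norm at most $C$ in the dual of
$\|\cdot\|_0$.

Let $\rho^-(\om)=\rho_{l(\om)}(\om)$ be the smallest, and $\rho^+(\om)$ the second
smallest, of the numbers $\rho_1(\om),\ldots,\rho_m(\om)$. Lemma \ref{L:alg}(a) gives
$(\sum_ca(c)^2[AJ_j]_{\om,c}^2)^{1/2}\le C\rho^+(\om)$. Choosing $l=l(\om)$ in the
definition of $D_j$ and using the Cauchy--Schwarz inequality, we get
$$\sum_ca(c)b(c)D_j(\om,c)\le C\rho^+(\om)\varphi_{l(\om)}(\om)
+\rho^-(\om)\varphi_0(\om).$$
On the set $\{\om:l(\om)=l\}$ we have $\rho^+\le\rho_{l'}$ for all $l'\ne l$. So the
restriction of $\rho^+$ to this set has $\|\cdot\|_{\ne l}$-norm at most $C$.
Similarly $\|\rho^-\|_0\le C$. Therefore the sum over $\om$ of the right side is at
most $C$.

Moreover $\sum_ca(c)b(c)[L_jAJ_j]_{c,c}\le\sum_cb(c)\rho_j(c)\le C$, and the same holds
for $B$. Altogether $\sum_ca(c)b(c)\delta_j(c)\le C$. If $a$ is supported in
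$\{\delta_j>\theta\}$, the supremum over $b$ yields $\|a\|_j\le C/\theta$.
\end{proof}

We recall what we need about $\Gamma$. It has Kazhdan's property (T), so the graphs of
its finite transitive actions form a family of expanders (see
\cite[Chapters 3 and 4]{Lu}). That is, if $\Gamma$ acts transitively on a finite set
$O$, and $h:O\to\K$ has the average $\bar h$, then
\begin{equation}\label{E:exp}
\sum_{z\in O}|h(z)-\bar h|^p\le C\sum_{s=1}^r\sum_{z\in O}|h(\sigma_sz)-h(z)|^p
\quad\text{for }p=1,2.
\end{equation}
Since $\Gamma$ maps onto $SL_3(\mathbb Z/N\mathbb Z)$ for each $N$, it acts
transitively on $P_i$, on the pairs of distinct points of $P_i$, and on
$P_{i'}\times P_i$ for $i'\ne i$.

\begin{Lem}\label{L:mult}
Let $0<\theta\le1$ and $i\in I$, and assume that $\delta_j(c)\le\theta$ for all $j\le m$
and $c\in P_i$. Then $|\tau_i(BA)-\tau_i(A)\tau_i(B)|\le C\theta$.
\end{Lem}

\begin{proof}
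Put $P=P_i$, $f=A_{11}$ and $g=B_{11}$. At a point $z=(\om,c)\in\Omega\times P$ all
seminorms of matrices derived from $A$ are taken at $(\om,c)$, and those of matrices
derived from $B$ at $(c,\om)$. Let
$$\alpha(z)=[A],\quad\beta(z)=[B],\quad D(z)=\sum_jD_j(z),\quad
H(z)=\tr\big(B(c,\om)A(\om,c)\big).$$
Then $\sum_zD(z)\le m\theta\,\#P$, and $2\#P\,\tau_i(BA)=\sum_zH(z)$, where $\om$ is
summed plane by plane. Call $(\om,c)$ and $(\om',c')$ {\em near} if
$d(\om,\om')+d(c,c')\le2$. The values of any of our seminorms at near points differ at
most by the factor $\kappa^{-2}$, and those of $D$ at most by $\kappa^{-4}$.

\smallskip\noindent{\em Step 1: Types of points.}
Call $z$ {\em negligible} if $\alpha\beta\le RD$ at $z$, where $R$ is a large constant.
The constants in this step do not depend on $R$. Suppose that $z$ is not negligible. By
Lemma \ref{L:alg}(a) there is a set $G$ of at least $m-2$ indices $j$ with
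$[AJ_j]\ge\alpha/C$ and $[L_jB]\ge\beta/C$. For $j\in G$ let $l(j)$ attain the minimum
in $D_j(z)$. Then
$$[L_{l(j)}AJ_j]\le CD/\beta\quad\text{and}\quad[L_jBJ_{l(j)}]\le CD/\alpha.$$
If $l(j)=l(j')=l$ for some $j\ne j'$, then Lemma \ref{L:alg}(a) gives
\begin{equation}\label{E:typel}
[L_lA]\le CD/\beta\quad\text{and}\quad[BJ_l]\le CD/\alpha,
\end{equation}
and we assign to $z$ the {\em type} $l$. Otherwise $j\mapsto l(j)$ is injective. If it
were not the identity, Lemma \ref{L:alg}(b) would give
$\alpha\le CD/\beta\le C\alpha/R$, which is impossible for large $R$. So it is the
identity, and for all $j$
\begin{equation}\label{E:type0}
[A-f\one],\ [U_jf-fU_j]\le CD/\beta\quad\text{and}\quad
[B-g\one],\ [U_jg-gU_j]\le CD/\alpha.
\end{equation}
In this case we assign to $z$ the {\em type} $0$.

Since $[f]\le[L_l(f\one)]$ and $[g]\le[(g\one)J_l]$, we have at every point
\begin{equation}\label{E:both}
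\alpha\le C([L_lA]+[A-f\one])\quad\text{and}\quad\beta\le C([BJ_l]+[B-g\one]).
\end{equation}
If two near points had different types, then Lemma \ref{L:alg}(a) or (\ref{E:both})
would give $\alpha\le C\alpha/R$. At a point of type $l\ge1$, (\ref{E:typel}) and
(\ref{E:both}) give $\alpha\le C\alpha/R+C[A-f\one]$, and similarly for $\beta$. We now
fix $R$ so large that near points never have different types, and that
\begin{equation}\label{E:deg}
\alpha\le C[A-f\one]\quad\text{and}\quad\beta\le C[B-g\one]
\quad\text{at points of type }l\ge1.
\end{equation}
From here on constants may depend on $R$. If exactly one of two near points has a given
type, then the other one is negligible. Therefore
\begin{equation}\label{E:bdry}
\alpha\beta\le CD\quad\text{at both points of such a pair.}
\end{equation}

\smallskip\noindent{\em Step 2: Negligible points and points of type $l\ge1$.}
At negligible points $|H|\le CD$. Let $Z$ be the set of points of type $l\ge1$ in
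$P'\times P$, where $P'$ is any plane. We have the identity
\begin{align*}
H(\om,c)={}&\sum_{u=1}^2\Big((BJ_l)_u(c,\om)A_{1u}(\om,c)
+B_{u2}(c,\om)(L_lA)_u(\om,c)\Big)\\
&+\eta\sum_{u=1}^2\Big(B_{u2}(c,\om)(U_lA_{1u})(\om,c)
-(B_{u2}U_l)(c,\om)A_{1u}(\om,c)\Big).
\end{align*}
On $Z$ the first line is at most $CD$ in modulus, by (\ref{E:typel}). The second line
vanishes unless $U_l$ is the composition with a generator $\sigma$. In that case it
equals $\Psi(\om,c)-\Psi(\sigma^{-1}\om,c)$, where
$\Psi(\om,c)=\eta\sum_uB_{u2}(c,\om)A_{1u}(\sigma\om,c)$. Its sum over $Z$ is then
$$\sum_{(\om,c)\in P'\times P}\Psi(\om,c)\big(1_Z(\om,c)-1_Z(\sigma\om,c)\big).$$
Since $|\Psi|\le C\alpha\beta$, we conclude from (\ref{E:bdry}) that
$|\sum_ZH|\le C\sum_{P'\times P}D$.

\smallskip\noindent{\em Step 3: Points of type $0$.}
Put $h(\om,c)=g(c,\om)f(\om,c)$ at points of type 0, and $h=0$ at all other points. By
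(\ref{E:type0}), $|H-2h|\le CD$ at points of type 0. If $U$ is the composition with
$\sigma_s$, then $(Uf-fU)(\om,\sigma_sc)=f(\sigma_s\om,\sigma_sc)-f(\om,c)$, and
likewise for $g$. Using (\ref{E:type0}) when both $z$ and
$\sigma_sz=(\sigma_s\om,\sigma_sc)$ have type 0, and (\ref{E:bdry}) when only one of them
has, we get
$$|h(\sigma_sz)-h(z)|\le CD(z)\quad\text{for all $z$ and $s$}.$$
If $U$ is the multiplication by $\chi$, then (\ref{E:type0}) shows that
$$|h(\om,c)|\le CD(\om,c)\quad\text{whenever }\chi(\om)\ne\chi(c).$$
Let $O$ be an orbit of $\Gamma$ in $\Omega\times P$ other than the diagonal of
$P\times P$. The first of these two estimates and (\ref{E:exp}) give
$\sum_O|h-\bar h|\le C\sum_OD$. The second applies to at least $2/9$ of the points of
$O$. It follows that $\#O\,|\bar h|\le C\sum_OD$, and so $\sum_O|h|\le C\sum_OD$.
Together with Step 2 this proves
\begin{equation}\label{E:diag}
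\Big|\tau_i(BA)-\frac1{\#P}\sum_{c\in P}h(c,c)\Big|\le C\theta.
\end{equation}

\smallskip\noindent{\em Step 4: The diagonal.}
At a point $(c,c)$ the hypothesis and Lemma \ref{L:alg}(b) give
\begin{equation}\label{E:cc}
[A-f\one],\ [U_jf-fU_j],\ [B-g\one],\ [U_jg-gU_j]\le C\theta.
\end{equation}
If $(c,c)$ does not have type 0, then $|f(c,c)g(c,c)|\le\alpha\beta\le C\theta$. This
is clear for a negligible point, and follows from (\ref{E:deg}) and (\ref{E:cc}) for the
other types. So we may replace $h(c,c)$ by $f(c,c)g(c,c)$ in (\ref{E:diag}).

By (\ref{E:cc}) the functions $c\mapsto f(c,c)$ and $c\mapsto g(c,c)$ change by at most
$C\theta$ along each edge of $P$. By (\ref{E:exp}) with $p=2$, the average of their
product differs from the product of their averages by at most $C\theta^2$. Again by
(\ref{E:cc}), these averages differ from $\tau_i(A)$ and $\tau_i(B)$ by at most
$C\theta$. The lemma follows.
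\end{proof}

\begin{proof}[Proof of Theorem \ref{T:char}]
Let $0<\theta\le1$, and let finitely many pairs $(A,B)$ in the unit ball of $\cL(Y)$ be
given. For $j\le m$ let $M_j$ be the union of the corresponding sets
$\{\delta_j>\theta\}$. By Lemma \ref{L:small} it is $j$-small. By Proposition
\ref{P:system} some plane $P_i$ misses all the $M_j$, and by Lemma \ref{L:mult} we have
$|\tau_i(BA)-\tau_i(A)\tau_i(B)|\le C\theta$ for all the given pairs. Hence the sets
$$\{i\in I:|\tau_i(BA)-\tau_i(A)\tau_i(B)|\le\vp\},\qquad A,B\in\cL(Y),\ \vp>0,$$
have the finite intersection property. Let $\mathcal U$ be an ultrafilter on $I$ which
contains them. Then $\tau(A)=\lim_{\mathcal U}\tau_i(A)$ is a character of $\cL(Y)$.
\end{proof}

\end{document}
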